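# Symplectic fillings of links of singularities: a Lefschetz theorem, and fillings smaller than the Milnor fiber

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a Lefschetz theorem for arbitrary Liouville fillings of links of complete intersection singularities of low degree. It implies that, when squares are added to any isolated hypersurface singularity, the reduced rational cohomology of every Liouville filling stays within bounded distance of the middle degree. The proof applies Steenrod powers to moduli spaces of lines. In contrast, we show that links of hypersurface singularities of high multiplicity have many Stein fillings in every dimension at least five, including fillings smaller than the Milnor fiber.

## 1. Introduction

The link $Y^{2n-1}$ of an isolated complete intersection singularity is filled by its Milnor fiber, which is homotopy equivalent to a wedge of $\mu$ spheres of dimension $n$. A basic problem is to decide how much of this topology the contact structure remembers. For $n=2$, simple singularities have unique minimal fillings [OO], while many other singularities have Stein fillings that are not Milnor fibers [BNP]. For $n\ge3$, uniqueness results are known for smooth points [McD] and ordinary double points [KO].

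Zhou [Z1] showed that the Milnor fiber of $z_0^k+\dots+z_n^k$ has a $(k-1)$-dilation for $k\le n$. He also showed that semi-dilations persist in all topologically simple fillings of an asymptotically dynamically convex manifold. This constrains the Floer theory of the fillings, but it gives no vanishing range for their homology. His recent rigidity theorems [Z2] concern complements of hypersurfaces in $\mathbb{CP}^n$.

We study the homology of fillings in two opposite regimes: low degree and high multiplicity. Throughout, $n\ge3$ and fillings are connected.

### 1.1. A Lefschetz theorem

Liouville domains need not satisfy the Andreotti–Frankel theorem, and they can have homology in degree $2n-1$ [McD, MNW]. Our first result restores a large part of that theorem, with no assumption on the first Chern class or fundamental group of the filling.

**Theorem A.** *Let $Y$ be the link of an $n$-dimensional isolated singularity cut out in $\mathbb C^{n+s}$ by $s\geq 1$ polynomials of degrees $k_1,\dots,k_s\ge2$. Assume that $e:=n-1-\sum(k_i-1)\ge1$, and let $p>\max k_i$ be a prime. Then every Liouville filling $W$ of $Y$ satisfies*
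$$H^d(W,Y;\mathbb F_p)=0\qquad\text{for } d\le 2\Big\lfloor \frac{e}{p-1}\Big\rfloor+1 .$$
*The same vanishing therefore holds over $\mathbb Q$.*

For example, every Liouville filling of the link of $z_0^4+\dots+z_n^4$ has trivial reduced rational cohomology up to degree $2\lfloor n/4\rfloor-1$. Any singularity can be written using quadratic equations, which gives the following.

**Corollary B.** *For every isolated hypersurface singularity $g(z_0,\dots,z_c)$ there is a constant $s$ with the following property. For all $n>c$ and every Liouville filling $W$ of the link of $g+z_{c+1}^2+\dots+z_n^2$, we have $\widetilde H^j(W;\mathbb Q)=0$ whenever $|j-n|>s$.*

Both results come from a statement about closed manifolds. In §2 we define an integer $N_e(X)$, the degree of the family of holomorphic spheres of area one and Chern number $e+2$ through a point.

**Theorem C.** *Let $(X,\omega)$ be a closed connected symplectic manifold and $h$ an integral lift of $[\omega]$. If the prime $p$ does not divide $N_e(X)$, then*
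$$h\,\cup\,:H^d(X;\mathbb F_p)\to H^{d+2}(X;\mathbb F_p)$$
*is injective for $d\le2\lfloor e/(p-1)\rfloor+1$.*

The range is sharp for $\mathbb{CP}^n$ and the Grassmannian $G(2,5)$ with $p=2$, and for even-dimensional quadrics with $p=3$.

**Remark 1.1.** Pulling cohomology classes back to a family of spheres goes back to [McD], and is also used in [P, Z2]. The lines in Theorem A are those that produce the dilation in [Z1]. Our additional input is the instability of Steenrod powers. Quantum Steenrod operations [SW] are a related interaction between these powers and rational curves, though we do not use them.

### 1.2. Fillings smaller than the Milnor fiber

Oba [O] and Lazarev [L] constructed contact manifolds of high dimension with many Stein fillings. We show that this phenomenon occurs for every hypersurface singularity of high multiplicity.

**Theorem D.** *For every $n\ge3$ there are positive integers $b,d$ with the following property. Let $f:(\mathbb C^{n+1},0)\to(\mathbb C,0)$ be an isolated singularity of multiplicity $m$ and Milnor number $\mu$. For every integer $j$ with*
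$$|j|\le\lfloor (m-1)/d\rfloor^{\,n+1},$$
*the link of $f$ has an $(n-1)$-connected Stein filling with $n$-th Betti number $\mu+jb$. For $n=3$ one can take $b=2$.*

For homogeneous singularities, $\mu=(m-1)^{n+1}$. So for large $m$, a definite proportion of the homology of the Milnor fiber can be removed without changing its contact boundary. The same can be done in closed manifolds.

**Corollary E.** *There is a closed $(n-1)$-connected $2n$-manifold $N$ with $b_n(N)=b$ such that every smooth hypersurface of degree $m$ in $\mathbb{CP}^{n+1}$ is homeomorphic to the connected sum of a closed symplectic manifold and $\lfloor (m-1)/d\rfloor^{n+1}$ copies of $N$. For $n=3$, we can take $N=S^3\times S^3$ and the homeomorphism to be a diffeomorphism.*

**Remark 1.2.** These results do not settle uniqueness of fillings for the examples of [Z1], since Theorem A leaves a range of degrees around $n$ undetermined. We also have no explicit bound for $d$ in Theorem D.

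**Organization of the paper.** We prove Theorem C in §2, and deduce Theorem A and Corollary B in §3. In §4 we embed Weinstein domains in Milnor fibers. Theorem D and Corollary E are proved in §5.

## 2. Lines and Steenrod powers

### 2.1. The number $N_e$

Let $(X^{2n},\omega)$ and $h$ be as in Theorem C. A *line* is a $J$-holomorphic sphere of area one. Since areas are integers, lines are simple and cannot bubble.

For generic $J$, the unparametrized lines of Chern number $e+2$ therefore form a closed oriented manifold $\mathcal M$ [MS]. Adding a marked point gives a $\mathbb{CP}^1$-bundle $\mathcal U=\mathcal U(X)\to\mathcal M$, of total dimension $2n+2e$, with an evaluation map $\mathrm{ev}:\mathcal U\to X$. Let $L$ be the vertical cotangent bundle and $\psi=c_1(L)$. Put
$$N_e(X)=\int_{\mathcal U}\mathrm{ev}^*[\mathrm{pt}]\,\psi^e\in\mathbb Z .$$
By the usual cobordism argument, this equals $\int_{\mathrm{ev}^{-1}(x)}\psi^e$ for any pair $(J,x)$ such that the lines through $x$ are cut out transversely.

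### 2.2. Proof of Theorem C

We also write $h$ for $\mathrm{ev}^*h$, and we suppress pullbacks from $\mathcal M$. Let $H\to\mathcal U$ be the line bundle with first Chern class $h$, equipped with a connection. It has degree one on the fibers. Its fiberwise holomorphic sections form a rank two bundle $E\to\mathcal M$, and there is an exact sequence
$$0\to L\otimes H\to E\to H\to0 .$$
Thus $v:=\psi+h$ satisfies $hv=c_2(E)$. By the Leray–Hirsch theorem, both $\{1,h\}$ and $\{1,v\}$ are bases of $H^*(\mathcal U;\mathbb F_p)$ over $H^*(\mathcal M;\mathbb F_p)$.

Suppose that $a\in H^d(X;\mathbb F_p)$ is nonzero and $ha=0$. Write $\mathrm{ev}^*a=\alpha+v\beta$ with $\alpha,\beta\in H^*(\mathcal M;\mathbb F_p)$. Multiplying by $h$ gives $h\alpha+c_2(E)\beta=0$, so $\alpha=0$. Hence
$$\mathrm{ev}^*a=v\beta,\qquad \deg\beta=d-2 .$$

Let $P$ be the total Steenrod power. For $p=2$ we take $P=\mathrm{Sq}$ and $P^i=\mathrm{Sq}^{2i}$. Since $v$ is an integral class of degree two, $P(v)=v(1+v^{p-1})$. The Cartan formula gives
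$$v\,P(\beta)=\mathrm{ev}^*P(a)\,(1+v^{p-1})^{-1}.$$
By Poincaré duality, choose $a'$ with $a'a=[\mathrm{pt}]$. Then $a'P(a)=[\mathrm{pt}]$ for degree reasons, and so
$$\mathrm{ev}^*a'\cdot v\,P(\beta)=\mathrm{ev}^*[\mathrm{pt}]\sum_{r\ge0}(-1)^rv^{r(p-1)}. \tag{2.1}$$

Take $i=\lfloor d/2\rfloor$. Since $2i>\deg\beta$, instability gives $P^i\beta=0$. The component of (2.1) in degree $2n+2i(p-1)$ now reads
$$\mathrm{ev}^*[\mathrm{pt}]\,v^{i(p-1)}=0 .$$
In the stated range, $i(p-1)\le e$, so $\mathrm{ev}^*[\mathrm{pt}]\,v^e=0$. Since $h\,\mathrm{ev}^*[\mathrm{pt}]=0$, integration over $\mathcal U$ gives $N_e(X)\equiv0\pmod p$. This is a contradiction. ∎

### 2.3. Hyperplane sections

**Proposition 2.1.** *Let $\Sigma\subset X$ be a connected symplectic hypersurface Poincaré dual to $h$. Then $N_e(X)=N_{e-1}(\Sigma)$ for $e\ge1$.*

*Proof.* Choose $J$ preserving $\Sigma$, generic on $\Sigma$ and generic away from $\Sigma$. A line not contained in $\Sigma$ is regular. By positivity of intersections, it meets $\Sigma$ once, transversely.

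Now consider a line in $\Sigma$. The tangential part of its linearized operator is onto. The normal part $D^\nu$ is a real linear Cauchy–Riemann operator on the pullback of the normal bundle $\nu$, which has degree one. So $D^\nu$ is onto, with kernel of real dimension four, and the line is regular in $X$.

A nonzero element of $\ker D^\nu$ has exactly one zero, and this zero is simple. Counting dimensions, we obtain two facts at any point $z$ of the line:

1. Evaluation $\ker D^\nu\to\nu_z$ is onto.
2. Differentiation maps the kernel of this evaluation isomorphically onto $L_z\otimes\nu_z$.

Both facts persist when $D^\nu$ is deformed to a complex linear operator, so these maps respect orientations.

By (1), $\mathrm{ev}$ is transverse to $\Sigma$. On $\mathrm{ev}^{-1}(\Sigma)$, the normal derivative at the marked point is a section of $L\otimes\mathrm{ev}^*\nu$. It vanishes exactly on $\mathcal U(\Sigma)$, and does so transversely by (2). Therefore
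$$N_e(X)=\int_{\mathrm{ev}^{-1}(\Sigma)}\mathrm{ev}^*[\mathrm{pt}_\Sigma]\,\psi^{e-1}(\psi+h)=N_{e-1}(\Sigma).\qquad∎$$

## 3. Liouville fillings of links

*Proof of Theorem A.* Fix a Milnor ball $B$. Perturb the equations generically, keeping their degrees. We obtain a smooth affine variety $V$ whose projective closure $\overline V$ is smooth and meets the hyperplane at infinity transversely in a complete intersection $\Sigma\subset\mathbb{CP}^{n+s-1}$.

Normalize the Fubini–Study form so that projective lines have area one. Its potential is a multiple of $\log(1+|z|^2)$, so $V\cap B$ is a Liouville subdomain with boundary $Y$. Moreover, $V$ is obtained from $V\cap B$ by attaching handles of index at most $n$.

Replace $V\cap B$ by a rescaled copy of $W$, together with a piece of symplectization. This gives a closed symplectic manifold $X\supset\Sigma$. The Liouville form of $V\setminus B$ extends over $W$, so $\Sigma$ is dual to $[\omega]$. Put $h=\mathrm{PD}[\Sigma]$.

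We compute $N_{e-1}(\Sigma)$ using the integrable structure. All lines through a general point $x\in\Sigma$ are free [K, II.3], so they are cut out transversely and form a smooth scheme of dimension $e-1$. This scheme is the zero locus in $\mathbb{CP}^{n+s-2}$ of the Taylor components at $x$ of the equations. The components of the $i$-th equation have degrees $1,\dots,k_i$, and $\psi$ restricts to the hyperplane class. By Bézout's theorem and Proposition 2.1,
$$N_e(X)=N_{e-1}(\Sigma)=\prod_i k_i!\,,$$
which is prime to $p$.

Use $\mathbb F_p$ coefficients, and put $d_0=2\lfloor e/(p-1)\rfloor+1$. Since $p\ge3$, we have $d_0\le e+1\le n-1$.

Multiplication by $h$ factors through restriction to $\Sigma$. By Theorem C, the restriction $H^d(X)\to H^d(\Sigma)$ is injective for $d\le d_0$. It is onto for $d\le n-2$, because the cohomology of $\Sigma$ in these degrees is spanned by powers of $h$. Hence
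$$H_{2n-d}(X\setminus\Sigma)\cong H^d(X,\Sigma)=0\qquad(d\le d_0).$$
Finally, $X\setminus\Sigma$ is obtained from $W$ by attaching handles of index at most $n$. Thus $H_j(W)\to H_j(X\setminus\Sigma)$ is injective for $j\ge n$. It follows that $H^d(W,Y)\cong H_{2n-d}(W)=0$ for $d\le d_0$. ∎

*Proof of Corollary B.* By finite determinacy, we may assume that $g$ is a polynomial. Introduce a variable $y_u$ for each monomial $u$ in $z_0,\dots,z_c$ of degree between $2$ and $\deg g$. For each $u$, choose a factorization $u=z_iu'$ and impose the equation $y_u=z_iy_{u'}$, where $y_{z_j}=z_j$.

In the new variables $g$ is linear. The stabilized singularity is therefore cut out by $s$ quadratic equations, with $s$ independent of $n$. The contact link does not depend on the embedding.

If $n\le s+1$, there is nothing to prove. Otherwise, Theorem A with $p=3$ gives $H^d(W,Y;\mathbb Q)=0$ for $d\le n-1-s$. The claim follows from Poincaré duality and the fact that $Y$ is $(n-2)$-connected. ∎

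## 4. Weinstein subdomains of Milnor fibers

We consider Weinstein domains up to Weinstein homotopy, and use their equivalence with Stein domains [CE]. A *Weinstein subdomain* is a subdomain whose complement is a Weinstein cobordism.

**Proposition 4.1.** *Let $W^{2n}$ be a connected Weinstein domain whose complex tangent bundle is trivial. There is an integer $d$ such that, for all $r\ge1$, the Milnor fiber of every isolated hypersurface singularity in $\mathbb C^{n+1}$ of multiplicity greater than $rd$ contains the disjoint union of $r^{n+1}$ copies of $W$ as a Weinstein subdomain.*

Approximating Stein domains by algebraic varieties is classical [S]. Here we need the approximation to be in codimension one and polynomially convex. We achieve this by placing the skeleton in a convex hypersurface and adapting Rudin's argument for peak sets [R].

### 4.1. Reduction to critical handles

**Lemma 4.2.** *$W$ is a Weinstein subdomain of a domain $W'$ with trivial complex tangent bundle, where $W'$ is obtained from the standard ball by attaching $n$-handles along a Legendrian link $\Lambda\subset S^{2n-1}$.*

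*Proof.* Fix a complex framing of $W$, order the handles by index, and let $W_0$ be the subcritical part.

On a framed Weinstein domain, any class in $\pi_{k-1}$ with $2\le k\le n$ can be killed by a Weinstein $k$-handle over which the framing extends. Indeed, the class is represented in the boundary. The framing then supplies a formal isotropic immersion with trivialized conformal symplectic normal bundle. Gromov's h-principle and general position realize it by an isotropic embedding. For $k=n$, stabilization makes the sphere loose without changing its Legendrian regular homotopy class [CE, Chapter 7].

Use subcritical handles of this kind to make $W_0$ $(n-2)$-connected. Its group $\pi_{n-1}=H_{n-1}$ is then free, and we kill a basis along a loose link. The result $W_0\cup C$ is flexible and contractible, with simply connected boundary. By the h-cobordism theorem and uniqueness of flexible structures [CE, Chapter 14], it is the standard ball.

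By general position, the attaching spheres of the critical handles of $W$ avoid the stable manifolds of $C$. We may therefore attach both collections of handles, in either order, as in [L]. This gives $W'$. ∎

### 4.2. A polynomially convex model

Let $D$ be a disjoint union of $n$-discs, one for each component of $\Lambda$. Map a collar of $\partial D$ onto the Lagrangian cone $\{t\lambda:\lambda\in\Lambda,\ 1\le t\le5\}$.

On each boundary sphere, the complexified differential is the clutching function of $TW'$, so it is null-homotopic. By the Gromov–Lees theorem [EM], the collar extends to a Lagrangian immersion of $D$ that maps the rest of $D$ into $\{|z|>4\}$. Generically there are finitely many double points, and a primitive of the Liouville form takes different values at the two preimages of each.

Let $K_0$ be the abstract union of the closed unit ball $\overline B_1$ and $D$. Thickening gives a complex manifold containing $K_0$, with a local biholomorphism $\pi$ to $\mathbb C^n$. We use two standard facts.

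1. **Handle attachment** [CE, Chapter 8]. The discs are totally real and attached $J$-orthogonally. Hence $K_0$ has arbitrarily small neighborhoods $\Omega$ that are Stein domains, Weinstein homotopic to $W'$, with skeleton contained in $K_0$.
2. **Mergelyan approximation** [FFW]. A smooth function on $K_0$ that is holomorphic near $\overline B_1$ can be approximated in $C^2(K_0)$ by functions holomorphic near $K_0$.

Choose a smooth convex function $\theta$ with $\theta=0$ on $[0,4]$, $\theta'>0$ on $(4,\infty)$, and $\theta'=1$ on $[9,\infty)$. Then $\rho(z)=\theta(|z|^2)$ is convex, with positive definite Hessian where $|z|>2$.

The form $2\pi^*\partial\rho$ is closed on $D$. Its real part is exact. Its imaginary part vanishes on the cone, and elsewhere it is a constant multiple of the Liouville form. Let $g$ be its primitive vanishing near $\partial D$, extended by zero over the ball. Then $\operatorname{Re}g=\rho\circ\pi$, and $\operatorname{Im}g$ separates the double points.

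**Lemma 4.3.** *If $G$ is holomorphic near $K_0$ and sufficiently close to $g$ in $C^2(K_0)$, then $\Psi=(\pi,G)$ embeds a neighborhood of $K_0$ in $\mathbb C^{n+1}$, and $K=\Psi(K_0)$ is polynomially convex.*

*Proof.* **Step 1: the inner part.** Let $E=K_0\cap\{|\pi|\le3\}$, regarded as a star-shaped subset of $\mathbb C^n$. By (1), it has a basis of pseudoconvex neighborhoods $U$. Each set $\{z:[0,1]z\subset U\}$ is a smaller pseudoconvex neighborhood. It is star-shaped, hence Runge. So $E$ is polynomially convex, and by the Oka–Weil theorem so is the graph $\Psi(E)$.

**Step 2: support functions.** Put $D'=D\cap\{|\pi|\ge5/2\}$. For $x\in D'$, let $a_x$ be the complex linear form with $a_x\circ d\pi=dG$ on $T_xD$. Define
$$\ell_x(z,w)=w-G(x)-a_x(z-\pi(x)),\qquad q_x=\ell_x-\epsilon\ell_x^2 .$$

First take $G=g$. Then $a_x=2\partial\rho$ at $\pi(x)$, and convexity gives
$$\operatorname{Re}\ell_x(\Psi(y))\ge c\,|\pi(y)-\pi(x)|^2\qquad(y\in K_0)$$
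for some $c>0$. If $\pi(y)=\pi(x)$ and $y\ne x$, then $\operatorname{Im}\ell_x(\Psi(y))\ne0$. For a fixed small $\epsilon>0$, we have $\operatorname{Re}q_x\ge\frac12\operatorname{Re}\ell_x+\epsilon(\operatorname{Im}\ell_x)^2$ on $K$. After decreasing $c$, we obtain
$$\operatorname{Re}q_x(\Psi(y))\ge c\operatorname{dist}(x,y)^2\qquad(x\in D',\ y\in K_0). \tag{4.1}$$
For every $G$, the function $q_x(\Psi(y))$ vanishes to second order on the diagonal. So (4.1) persists for $G$ close to $g$ in $C^2$.

The double points of $\pi$ lie in $D'$, so (4.1) shows that $\Psi$ is injective on $K_0$. Being an immersion, it embeds a neighborhood of $K_0$.

**Step 3: the hull.** Suppose that $\zeta\notin K$ lies in the polynomial hull of $K$. There is a probability measure $\sigma$ on $K$ that represents evaluation of entire functions at $\zeta$. It is not a point mass, so (4.1) gives $\operatorname{Re}q_x(\zeta)>0$, uniformly in $x\in D'$.

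For a continuous function $\chi$ supported in the interior of $D'$, consider the entire functions
$$u_t=t^{n/2}\int_{D'}\chi(x)\,e^{-tq_x}\,dx .$$
As $t\to\infty$, we have $u_t(\zeta)\to0$. By (4.1), the $u_t$ are uniformly bounded on $K$, and $u_t(\Psi(y))\to\chi(y)\kappa(y)$. Here $\kappa(y)$ is the Gaussian integral of a complex quadratic form with positive definite real part, so $\kappa$ is continuous and nowhere zero.

Dominated convergence gives $\int\chi\kappa\,d\sigma=0$ for all $\chi$. Hence $\sigma$ is supported on $\Psi(E)$. Step 1 then implies $\zeta\in\Psi(E)$, a contradiction. ∎

### 4.3. From polynomial convexity to subdomains

**Lemma 4.4.** *Let $F$ be the intersection of a ball $B$ centered at the origin with a smooth hypersurface transverse to $\partial B$. Let $(\Omega,\phi)$ be a Stein domain, possibly disconnected, whose skeleton lies in a compact set $K_0\subset\operatorname{int}\Omega$. Suppose that a neighborhood of $K_0$ embeds holomorphically in $\operatorname{int}F$, and that the image $K$ of $K_0$ is polynomially convex. Then $\Omega$ is a Weinstein subdomain of $F$.*

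*Proof.* By [H, Theorem 2.6.11], there is a strictly plurisubharmonic function $\sigma_0$ that is negative on $K$ and positive outside any prescribed neighborhood of $K$. After taking a regularized maximum, we may assume that it is an increasing function of $|z|^2$ near $\partial B$ and attains its maximum there. Compose it with a convex function that vanishes on $(-\infty,0]$ and has positive derivative on $(0,\infty)$. Call the result $\sigma_1$.

Choose a cutoff $\chi$ supported in the embedded neighborhood and equal to one near $F\cap\{\sigma_0\le0\}$. For small $\delta>0$, the function $\Phi=\sigma_1+\delta\chi\phi$ is strictly plurisubharmonic on $F$, and it equals $\delta\phi$ near $K$. Perturb it away from $K$ so that it is Morse. It defines a Weinstein structure homotopic to the original one.

The negative Liouville flow shrinks $\Omega$ into the region where $\Phi=\delta\phi$. This gives a Liouville subdomain $\Omega'\subset F$. On an exterior collar of $\partial\Omega'$ with flow coordinate $t$, replace $\Phi$ by
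$$\beta(t)\Phi+(1-\beta(t))(t-M),$$
where $\beta$ increases from $0$ to $1$ and $M\gg0$. The new function increases along the flow and is constant on $\partial\Omega'$. Hence the complement of $\Omega'$ is a Weinstein cobordism. ∎

*Proof of Proposition 4.1.* It suffices to embed copies of $W'$. Fix $G$ as in Lemma 4.3. The map $(x,s)\mapsto(\pi(x),G(x)+s)$ is biholomorphic near $K_0\times\{0\}$, so $s$ is a holomorphic function near $K$.

Translate $K$ into the region where all coordinates have positive real part. Choose a compact polynomially convex neighborhood $A$ of $K$ in this region, on which $s$ is defined.

Call a holomorphic function on $A$ *good* if, near $K$, its zero set is the image of a map $(\pi,G+\eta)$ to which Lemma 4.3 applies. By Rouché's theorem and the Cauchy estimates, all functions in some uniform neighborhood of $s$ are good. By the Oka–Weil theorem, the interior of this neighborhood contains a polynomial $R$. Let $d=\deg R$.

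Let $\nu_r(z)=(z_0^r,\dots,z_n^r)$ and $R_r=R\circ\nu_r$. The polynomially convex set $\nu_r^{-1}(A)$ consists of $r^{n+1}$ disjoint copies $A_j$ of $A$.

Given $f$ of multiplicity $m>rd$, set
$$\tilde f(z)=f(z)+\tau\,\delta^{rd}R_r(z/\delta),\qquad0<\delta\le1 .$$
For small $\tau>0$, this is a small deformation of $f$ on a fixed Milnor ball $B$, uniformly in $\delta$. On the other hand, on compact sets,
$$\frac{\tilde f(\delta z)}{\tau\delta^{rd}}=R_r(z)+O(\delta^{m-rd}/\tau).$$
Fix $\tau$, take $\delta$ small, and add a sufficiently small generic constant to $\tilde f$. Then $F=\{\tilde f=0\}\cap B$ is smooth and is the Milnor fiber of $f$ up to deformation. The rescaled function is good on each $A_j$.

We thus obtain $r^{n+1}$ copies $K_j\subset A_j$ of $K_0$, each with $\nu_r(K_j)$ polynomially convex. Their union is polynomially convex, by the Oka–Weil theorem on $\bigsqcup A_j$. After rescaling by $\delta$, Lemma 4.4 applies. ∎

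## 5. Applications

We use the following result of Lazarev [L, §1.2].

**Theorem 5.1 (Lazarev).** *Let $W_1,\dots,W_l$ be Weinstein domains of dimension $2n\ge6$ with almost contactomorphic boundaries. Then there are Weinstein domains $R_i$, almost symplectomorphic to $W_i$, whose boundaries are contactomorphic.*

The next lemma is a version of the standard construction of homotopically trivial exotic contact spheres. We include it because we need a trivial tangent bundle.

**Lemma 5.2.** *There is an $(n-1)$-connected Weinstein domain $Z^{2n}$ with trivial complex tangent bundle and $b_n(Z)>0$, whose boundary is almost contactomorphic to the standard sphere. For $n=3$, one can take $Z=(S^3\times S^3)\setminus\operatorname{int}D^6$.*

*Proof.* Consider framed manifolds $Z$ built from a ball and $n$-handles, with an identification $\partial Z=S^{2n-1}$. Comparing the framing with the standard one on the ball gives a class $o(Z)\in\pi_{2n-1}SO(2n)$, additive under boundary connected sum. If $o(Z)$ comes from $\pi_{2n-1}U(n)$, then the almost complex structure defined by the framing is standard on the boundary. Eliashberg's existence theorem [CE] then provides the required Weinstein structure.

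Rationally, $o(Z)$ is determined by its Euler number $\pm b_n(Z)$ and, for even $n$, its Pontryagin number $p_{n/2}$. The image of $\pi_{2n-1}U(n)$ has nonzero Euler number. For even $n$, it spans the line on which $p_{n/2}$ is $2(-1)^{n/2}$ times the Euler number.

For odd $n$, a boundary connected sum of sufficiently many punctured copies of $S^n\times S^n$ therefore works. For $n=3$ one copy suffices, since $\pi_5(SO(6)/U(3))=0$.

For even $n$, the signature theorem gives $\operatorname{sign}(Z)=\pm s\,p_{n/2}$, where the leading coefficient $s$ of the $L$-polynomial satisfies $0<s\le1/3$. So we need $\operatorname{sign}(Z)/b_n(Z)$ to equal a prescribed rational number of absolute value $2s<1$. We achieve this by summing punctured copies of $S^n\times S^n$ and $\pm E_8$-plumbings, taking the number of plumbings divisible by $|bP_{2n}|$. A further multiple removes the torsion obstruction. ∎

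*Proof of Theorem D.* Apply Theorem 5.1 to the ball, $Z$, and $Z\natural Z$. We obtain Weinstein domains $R_-,R_0,R_+$ with the same contact boundary, and $R_0$ has trivial complex tangent bundle. Let $b=b_n(Z)$, and let $d$ be given by Proposition 4.1 for $R_0$.

With $r=\lfloor(m-1)/d\rfloor$, the Milnor fiber contains $r^{n+1}$ disjoint copies of $R_0$ whose complement is a Weinstein cobordism. Replace $|j|$ of these copies by $R_+$ if $j>0$, or by $R_-$ if $j<0$. The result is a Weinstein filling of the link, hence a Stein filling.

All the cuts are along $(2n-1)$-spheres. By van Kampen's theorem and the Mayer–Vietoris sequence, the new filling is $(n-1)$-connected, with $n$-th Betti number $\mu+jb$. ∎

*Proof of Corollary E.* We may take the hypersurface to be the Fermat hypersurface. Its affine part contains the Milnor fiber of $z_0^m+\dots+z_n^m$ as a Liouville subdomain. Homotopic Liouville domains have exact symplectomorphic completions [CE, Chapter 11]. Hence the hypersurface contains $r^{n+1}$ disjoint rescaled copies of $R_0$.

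Replacing each copy by $R_-$ gives a closed symplectic manifold. Up to homeomorphism, each replacement removes a connected summand $N=Z\cup D^{2n}$. For $n=3$ this holds smoothly, because every diffeomorphism of $S^5$ extends over the ball. ∎
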